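\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\widehat{\mathbb{C}}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\title{Three-point functions for SLE with spiral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $\kappa\in[2,4]$, we compute the partition function of a network of SLE$_\kappa$ curves that joins three points of the sphere and has a prescribed spiraling rate at each of them. The answer is a product of double Gamma functions. This establishes for SLE the formula that Jacobsen, Nivesvivat, Ribault and Roux conjectured for the structure constants of critical loop models. We allow arbitrary spins, and all numbers of legs that satisfy the triangle inequalities and add up to at least four. A contour identity for a holomorphic observable gives a shift equation, and a sharp moment bound for the conformal radius makes its solution unique. As an application, we find the law of the logarithmic capacity of whole-plane multiple SLE with spiral.
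\end{abstract}

\section{Introduction}

\subsection{Background on SLE with spiral}

Krusell, Wang and Wu \cite{KWW} proved that an interchangeable commuting pair of radial SLE curves is either a two-sided radial SLE with spiral, or a chordal SLE weighted by a power of a conformal radius. They suggested viewing the spiral as a curve-generating operator with complex conformal weights. The construction and the classification have since been studied for any number of curves \cite{HPW,HW}.

Throughout, $\kappa\in[2,4]$ and
\[
b=\beta^2=\frac4\kappa,\qquad h=\frac{6-\kappa}{2\kappa},\qquad c=h(3\kappa-8),\qquad
\Delta(n,\mu)=\frac{n^2-\mu^2}{2\kappa}-\frac{(4-\kappa)^2}{8\kappa}.
\]
Let $D$ be simply connected, with an interior point $z$ and boundary points $x_1,\dots,x_n$. Let $\varphi$ map $D$ onto the unit disc, with $\varphi(z)=0$, $\varphi'(z)>0$ and $\varphi(x_k)=\ee^{\ii\theta_k}$. Set
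\begin{equation}\label{eq:G}
G_n^\mu(D)=\varphi'(z)^{\Delta(n,\mu)}\prod_k|\varphi'(x_k)|^h\prod_{k<l}|\ee^{\ii\theta_k}-\ee^{\ii\theta_l}|^{2/\kappa}\exp\Big(\frac\mu\kappa\sum_k\theta_k\Big).
\end{equation}
For $n\ge1$, this is the partition function of $n$-radial SLE$_\kappa$ with spiraling rate $\mu$. For $n=0$, it is a power of the conformal radius $\CR=1/\varphi'(z)$. The two families of \cite{KWW} correspond to $n=2$ and $n=0$.

In the conformal field theory of loop models, \eqref{eq:G} describes one insertion of the field $V_{(r,s)}$ with $r=n/2$ and $s=-2\ii\mu/\kappa$. The interaction of these fields is measured by their three-point constants. Jacobsen, Nivesvivat, Ribault and Roux \cite{JNRR} conjectured that, up to the normalization of the fields, these are
\begin{equation}\label{eq:JNRR}
\mathsf C_{123}=\prod_{\epsilon_1,\epsilon_2,\epsilon_3=\pm}\Gamma_\beta\Big(\frac{\beta+\beta^{-1}}2+\frac\beta2\Big|\sum_j\epsilon_jr_j\Big|+\frac1{2\beta}\sum_j\epsilon_js_j\Big)^{-1},
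\end{equation}
where $\Gamma_\beta$ is the double Gamma function. Lattice and bootstrap evidence is collected in \cite{ACJ}. Ang, Cai, Sun and Wu \cite{ACSW} proved spinless cases with zero or two legs at each point, using Liouville quantum gravity. The goal of this article is to prove \eqref{eq:JNRR} with spins and with any number of legs.

\subsection{SLE networks}

Let $z_1=0$, $z_2=1$, $z_3=\infty$, with indices modulo $3$. We use the local coordinates
\[
\zeta_1=w,\qquad \zeta_2=(w-1)/w,\qquad \zeta_3=1/(1-w).
\]
A \emph{network} of type $m=(m_1,m_2,m_3)$ consists of $N=m_1+m_2+m_3$ simple curves, called edges. They are disjoint except at their endpoints, and $m_j$ of them join the two vertices other than $z_j$. We call these the edges \emph{opposite} to $z_j$. The vertex $z_j$ has $n_j=N-m_j$ legs. The triples $(n_1,n_2,n_3)$ that occur are those with even sum that satisfy the triangle inequalities.

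For $\mu\in\R^3$, we construct in Section~\ref{sec:net} a finite measure on such networks. Near $z_j$ it is built from whole-plane $n_j$-radial SLE with spiraling rate $\mu_j$. Elsewhere it is the usual multiple SLE measure. Its normalization is fixed by the following property. If $m_j\ge1$, then cutting along the opposite edges leaves a simply connected domain $D\ni z_j$. In $D$, the remaining curves form an $n_j$-radial SLE and contribute the factor $G^{\mu_j}_{n_j}(D)$. The total mass $C(m;\mu)$ of the measure is the \emph{three-point function}.

\subsection{Main result: an exact formula}

Write $\Gamma_*(x)=\Gamma_\beta(x/\beta)$. This function has no zeros, its poles lie in $(-\infty,0]$, and
\begin{equation}\label{eq:shiftGamma}
\Gamma_*(x+b)=\sqrt{2\pi}\,\beta^{x-1/2}\,\Gamma_*(x)/\Gamma(x).
\end{equation}
For $p\in\mathbb C^3$, let
\[
\mathcal S(p)=\frac1{\Gamma_*\big(\frac{1+b+p_1+p_2+p_3}2\big)}\prod_{j=1}^3\frac{\Gamma_*(p_j+b)}{\Gamma_*\big(\frac{1+b+p_{j+1}+p_{j-1}-p_j}2\big)}.
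\]

\begin{thm}\label{thm:main}
Fix $\kappa\in[2,4]$. There is a constant $\mathsf c_\kappa>0$ such that, for all $m$ with $N\ge2$ and all $\mu\in\R^3$,
\[
C(m;\mu)=\mathsf c_\kappa\Big(\frac{\beta^{1-b}\,\Gamma(2b-1)}{\Gamma(b)}\Big)^{N}\mathcal S(p^+)\,\mathcal S(p^-),\qquad p_j^\pm=\frac2\kappa(n_j\pm\ii\mu_j).
\]
\end{thm}

Real values of $s$ are reached by analytic continuation in $\mu$. For $\mu_0=\ii(4-\kappa)/2$ we have $G_0^{\mu_0}=1$, so $B(n,\mu)=C((0,0,n);\mu,\mu,\mu_0)$ is the two-point function. Let the index $0$ in \eqref{eq:JNRR} denote the identity field $(r,s)=(0,1-b)$.

\begin{cor}\label{cor:JNRR}
If $n_1,n_2,n_3\ge2$, then, with a constant $\mathsf c'_\kappa$ that depends only on $\kappa$,
\[
\frac{C(m;\mu)}{\sqrt{B(n_1,\mu_1)B(n_2,\mu_2)B(n_3,\mu_3)}}=\mathsf c'_\kappa\,\frac{\mathsf C_{123}}{\sqrt{\mathsf C_{011}\mathsf C_{022}\mathsf C_{033}}}.
\]
\end{cor}

\begin{cor}\label{cor:cap}
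Let $N\ge2$, and let $\gamma$ be the union of the curves of a whole-plane $N$-radial SLE$_\kappa$ from $0$ to $1$ with spiraling rate $\mu$. For $\lambda>\kappa/8-1$ and $s^2=(b-1)^2-2b\lambda$, its logarithmic capacity satisfies $\mathbb E[\capa(\gamma)^{-\lambda}]=F(s)/F(b-1)$, where
\[
F(s)=\prod_\pm\frac{\Gamma_*(b\pm s)}{\Gamma_*\big(\frac{1+b\pm s}2\big)^2\,\Gamma_*\big(\frac{1+b(N+1+\ii\mu)\pm s}2\big)\,\Gamma_*\big(\frac{1+b(N+1-\ii\mu)\pm s}2\big)}.
\]
\end{cor}

\subsection{Comments}

The proof has two parts. In Section~\ref{sec:shift}, we let one additional leg end at a point of a face. The result is holomorphic in that point, and Cauchy's theorem relates networks that differ by the position of one edge. In Section~\ref{sec:solve}, we show that this shift equation determines $C$ up to a periodic function. A moment bound for the conformal radius then forces that function to be constant. The a priori estimates are in the appendices.

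Deriving structure constants from shift equations goes back to Teschner \cite{Tes}. Ribault \cite{Rib} argued that complex spins are needed to do so in loop models. Our observable is a continuum version of Smirnov's parafermion, and its three-term relation is modeled on the lattice relation in \cite{DS}. The construction of the measure follows Lawler \cite{Law} and Field--Lawler \cite{FL}. Other approaches to exact formulas that work directly with SLE appear in \cite{MW,JSW}.

We do not treat $\kappa\notin[2,4]$, a single edge ($N=1$), or leg numbers that violate the triangle inequalities. We do not compute the overall constant $\mathsf c_\kappa$, and we make no claim about lattice limits.

\section{SLE networks and their partition functions}\label{sec:net}

We write $\sn(x)=2\sin(x/2)$. The letter $\eta$ denotes small positive constants and $R$ denotes large ones.

\subsection{SLE measures}

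Let $\B_\Omega(A,A')$ be the mass of Brownian loops in $\Omega$ that meet both $A$ and $A'$. For simply connected $D$, let $H_D$ be the boundary Poisson kernel, with $H_\HH(x,y)=|x-y|^{-2}$. Let $\Q_D$ be $H_D(x,y)^h$ times the law of chordal SLE$_\kappa$ from $x$ to $y$.

For disjoint chords $\gamma=(\gamma_k)$ in a finitely connected domain $\Omega$, we follow \cite{Law}. Take disjoint simply connected domains $U_k$ that agree with $\Omega$ near the endpoints of $\gamma_k$. On the event that $\gamma_k\subset U_k$ for all $k$, set
\[
\Q_\Omega=\exp\Big(-\frac c2\B_\Omega\big(\gamma,\Omega\setminus\textstyle\bigcup_kU_k\big)\Big)\prod_k\Q_{U_k}.
\]
Conformal restriction \cite{LSW}, reversibility and the Markov property of SLE give three rules.
\begin{itemize}
\item[(R)] $\Q_{\Omega'}=1\{\gamma\subset\Omega'\}\exp(\frac c2\B_\Omega(\gamma,\Omega\setminus\Omega'))\,\Q_\Omega$ for $\Omega'\subset\Omega$.
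\item[(C)] $\Q_\Omega(\ud\gamma,\ud\gamma')=\Q_\Omega(\ud\gamma)\,\Q_{\Omega\setminus\gamma}(\ud\gamma')$.
\item[(M)] $\Q_\Omega(\ud\sigma,\ud\gamma')=\W_\Omega(\ud\sigma)\,\Q_{\Omega\setminus\sigma}(\ud\gamma')$. Here $\sigma$ consists of initial segments grown up to stopping times, and $\gamma'$ is the rest. The measure $\W_\Omega$ does not depend on the targets, and it also satisfies (R).
\end{itemize}
Quantities attached to a tip are densities of weight $\pm h$, and the local coordinate cancels in these products. We evaluate a single factor in the uniformizing coordinate. We call $F$ a martingale if the measures $\W_\Omega(\ud\sigma)F(\Omega\setminus\sigma)$ are consistent.

In a simply connected domain, let $t=-\ii\log\varphi$. Put charges $\sigma_k$ at points $t_k$, with charge $1$ at each tip, and let $h(\sigma)=\sigma(2\sigma+4-\kappa)/(2\kappa)$. The Coulomb gas function
\begin{equation}\label{eq:CG}
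\varphi'(z)^{\Delta(\sum\sigma_k,\mu)}\prod_k(t_k')^{h(\sigma_k)}\prod_{k<l}\sn(t_k-t_l)^{2\sigma_k\sigma_l/\kappa}\exp\Big(\frac\mu\kappa\sum_k\sigma_kt_k\Big)
\end{equation}
is a local martingale, by It\^o's formula; see \cite{Dub,Zha}. The function $G_n^\mu$ is a true martingale. It defines $n$-radial SLE, whose curves are simple and disjoint and tend to $z$ \cite{HPW}. When all curves grow at unit speed, the driving angles satisfy
\begin{equation}\label{eq:Dyson}
\ud\theta_k=\sqrt\kappa\,\ud B_k+2\sum_{l\ne k}\cot\big((\theta_k-\theta_l)/2\big)\ud t+\mu\,\ud t.
\end{equation}
The gaps form a gradient diffusion with a convex potential on a simplex. Its stationary density is proportional to $\prod|\sn(\theta_k-\theta_l)|^{8/\kappa}$. At each positive time, the transition density is bounded above and below by multiples of the stationary one \cite{Wan,HL}. We refer to this as the \emph{mixing bound}.

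\subsection{Germs}

A \emph{germ} $K$ at $\zeta=0$ is an initial part of the whole-plane process from $0$ to $\infty$ driven by the stationary solution of \eqref{eq:Dyson}. We denote its law by $\mathsf P$. Let $g$ map $\Sp\setminus K$ onto $\{|u|>1\}$, with $g(\zeta)\sim\zeta/\capa K$, and let $\xi_k$ be the arguments of the images of the tips. For the target $\infty$, formula \eqref{eq:G} becomes
\[
G(K)=(\capa K)^{\Delta(n,\mu)}\prod_{k<l}|\sn(\xi_k-\xi_l)|^{2/\kappa}\exp\Big(-\frac\mu\kappa\sum_k\xi_k\Big).
\]
Let $\Lambda(A,A')$ be the normalized loop measure of \cite{FL}. It is symmetric and M\"obius invariant, and
\begin{equation}\label{eq:Lambda}
\Lambda(A\cup\sigma,A')=\Lambda(A,A')+\B_{\Sp\setminus A}(\sigma,A').
\end{equation}
For a small hull $K$ at $0\in D$, we have $\Lambda(D^c,K)=-\log\log(1/\capa K)+o(1)$.

\begin{lem}\label{lem:inward}
There is $A(n,\mu)\in(0,\infty)$ with the following property. Let $D\ni0$ be simply connected, with $n$ marked boundary points. Consider
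\[
A(n,\mu)^{-1}\,\mathsf P(\ud K)\,G(K)^{-1}\ee^{\frac c2\Lambda(D^c,K)}\,\Q_{D\setminus K}(\ud\gamma),
\]
where $\gamma$ joins the tips to the marked points in any homotopy class, and the $\xi_k$ are lifted to $\R$ along $\gamma$ from the lifts $\theta_k$. This measure is $G_n^\mu(D)$ times the law of $n$-radial SLE in $D$.
\end{lem}

\begin{proof}
Let $\nu_D=\mathsf P\,G^{-1}\ee^{\frac c2\Lambda(D^c,\cdot)}$. By (R) and \eqref{eq:Lambda}, we have $\nu_D(K\cup\sigma)=\nu_D(K)\W_{D\setminus K}(\sigma)$. Hence the measure does not depend on where the germ is stopped.

We first show that $\nu_D$ is conformally covariant. Let $f:D\to D'$ be conformal, with $f(0)=0$ and $f'(0)>0$. The measure $\mathsf P'=G\,\ee^{-\frac c2\Lambda(D'^c,\cdot)}f_*\nu_D$ has the same transition kernel as $\mathsf P$. On germs stopped at a small scale, its density with respect to $f_*\mathsf P$ tends uniformly to $f'(0)^{\Delta}$. Indeed, the ratio of the capacities tends to $f'(0)$, the induced map of the circle tends to the identity in $C^1$, and the difference of the two terms $\Lambda$ tends to zero.

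Thus $\mathsf P'$ is obtained by running \eqref{eq:Dyson} from arbitrarily small hulls. By the mixing bound, we can couple its driving angles with those of $\mathsf P$ from an arbitrarily small capacity $\delta$ onwards, with probability close to one. Two exterior maps of capacity $\delta$ differ by $O(\delta)$, so the curves are then $O(\delta)$-close. Hence $\mathsf P'=f'(0)^\Delta\,\mathsf P$. Covariance under rotations is clear.

It follows that the total mass divided by $G^\mu_n(D)$ is a function of the gaps only. This function is integrable, by Lemma~\ref{lem:moments}(a). By (M), applied at the marked points, it is harmonic for \eqref{eq:Dyson}. So it is constant, and (M) then identifies the law.
\end{proof}

\subsection{The network measure}

Take small germs $K_j$ at $z_j$, in the coordinates $\zeta_j$, with $n_j$ legs and spiraling rates $\mu_j$. Join their tips by chords in $\Omega=\Sp\setminus\bigcup K_j$ so as to form a network of type $m$.

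The \emph{reference network} has its edges along the real line, so that the legs leave each vertex at the angles $0$ and $\pi$. Any configuration is joined to it by an isotopy that fixes the vertices, and this isotopy is unique up to homotopy. We use it to lift all angles and to choose all branches below. The \emph{twist} $\Theta_j$ is the sum of the lifted angles $\xi_k$ at $z_j$, minus its reference value. We use $\Theta_j$ in place of $\sum\xi_k$ in $G(K_j)$, and set
\begin{equation}\label{eq:MK}
\M_K=\ee^{\frac c2\Lambda(K)}\prod_j\big(A(n_j,\mu_j)G(K_j)\big)^{-1}\,\Q_\Omega,\qquad \M=\int\prod_j\mathsf P(\ud K_j)\,\M_K.
\end{equation}
Here $\Lambda(K)=\Lambda(K_1,K_2)+\Lambda(K_1\cup K_2,K_3)$, which is symmetric in the three hulls. As in Lemma~\ref{lem:inward}, $\M$ does not depend on where the germs are stopped. Its total mass is $C(m;\mu)$.

If $n_j=0$, we omit $K_j$, and $C(m;\mu)$ is the $\M$-integral of $G_0^{\mu_j}$ for the face containing $z_j$. By conformal covariance, $C$ is invariant under simultaneous permutations of $m$ and $\mu$.

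Suppose that $m_j\ge1$. Let $D_j$ be the component containing $z_j$ of the complement of the opposite edges and the other two germs. By (R), (C), \eqref{eq:Lambda} and Lemma~\ref{lem:inward},
\begin{equation}\label{eq:inward}
C(m;\mu)=\int G^{\mu_j}_{n_j}(D_j)\,\ud\M^{(j)},
\end{equation}
where the measure $\M^{(j)}$ on $D_j$ does not depend on $\mu_j$. We have $|G^{\mu+\ii y}_n|=G_n^\mu\,\CR^{-y^2/(2\kappa)}$. By Lemma~\ref{lem:moments}, $C$ is finite, and $\CR^{-a}$ is $\M$-integrable for $a<1/2$. Therefore
\begin{equation}\label{eq:strip}
\text{if $m_j\ge1$, then $C(m;\mu)$ extends holomorphically in $\mu_j$ to $|\operatorname{Im}\mu_j|<\sqrt\kappa$.}
\end{equation}

We will use two classical theorems on tubes \cite{JP,Hor}. Let $S_1,S_2$ be open horizontal strips containing $\R$. The \emph{cross theorem} says that a separately holomorphic function on $(S_1\times\R)\cup(\R\times S_2)$ extends holomorphically to the tube over the interior of the convex hull of the two imaginary segments. \emph{Bochner's theorem} says that a holomorphic function on a tube with connected open base extends to the convex hull.

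\section{The shift equation}\label{sec:shift}

In this section $m$ has $N-1\ge1$ edges. We assume that either at most one $m_j$ vanishes (the \emph{generic case}), or $m=(0,0,N-1)$ (the \emph{degenerate case}). Let $\be_j$ be the unit vectors, and set $\nu_j=n_j+1$ and $p_j=2(\nu_j+\ii\mu_j)/\kappa$.

\begin{prop}\label{prop:shift}
For $\mu\in\R^3$, the following quantity takes the same value for $j=1$ and $j=3$:
\[
\frac{C(m+\be_j;\mu+\ii\be_j)}{\Gamma(p_j)\,\Gamma\big(\frac{1+p_{j+1}+p_{j-1}-p_j}2\big)}.
\]
\end{prop}

In the degenerate case, it suffices to prove this for small $\mu_3\ne0$, which we assume from now on. Indeed, both sides are real analytic in $\mu_3$, by \eqref{eq:strip} and the cross theorem.

\subsection{Hypergeometric test functions}

Set $a_j'=\frac2\kappa-\frac12-\frac{p_j}2$. Set $a_j=\frac2\kappa-\frac32+\frac{p_j}2$ for $j=1,3$, and $a_2=\frac2\kappa-\frac12+\frac{p_2}2$. These are the exponents of a Riemann equation for differentials of weight $1-h$. Let
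\[
\chi_j=\zeta_j^{a_j}(1+O(\zeta_j))\,(\ud\zeta_j)^{1-h}
\]
be its solution, continued to both half-planes through $0<\zeta_j<1$. In the coordinate $w$, we take $(\ud\zeta_j/\ud w)^{1-h}$ positive on the real interval opposite to $z_j$. Define
\[
r_1=\tfrac{1+p_2+p_3-p_1}2,\quad r_2=\tfrac{p_1+p_3-p_2-1}2,\quad r_3=\tfrac{1+p_1+p_2-p_3}2,\quad \lambda_j=\frac1{\Gamma(r_j)\Gamma(r_{j+1}+r_{j-1})},
\]
\[
\tau=-\ee^{-2\pi\ii/\kappa},\qquad \omega_j=\exp\Big(\ii\pi\Big(\frac{p_j+p_{j+1}-p_{j-1}}4+\frac{1-h}2-\frac1{2\kappa}\Big)\Big).
\]
In the upper half-plane, we have
\begin{equation}\label{eq:three}
\tau\lambda_1\chi_1/\omega_1=\tau^{-1}\lambda_2\chi_2/\omega_2+\lambda_3\chi_3/\omega_3.
\end{equation}
In the lower half-plane, the same holds with $\tau$ and the $\omega_j$ inverted.

To see this, integrate
\[
w^{a_1}(w-1)^{a_2}(w-u)^{1-r_1-r_2-r_3}u^{r_1-1}(u-1)^{r_2-1}\,\ud u
\]
along the lower side of the real line. The three intervals give solutions whose sum is zero. Evaluating each one at the opposite vertex by the Beta integral, we obtain
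\[
\lambda_1\chi_1+\ee^{\ii\pi(\frac{p_1-p_3}2-\frac2\kappa)}\lambda_2\ee^{2\pi\ii h}\chi_2+\ee^{\ii\pi(\frac{p_2-p_3}2+\frac2\kappa)}\lambda_3\chi_3=0.
\]
This is \eqref{eq:three}, because $\tau^3=\ee^{-2\pi\ii h}$. The identity extends analytically to parameters for which the integrals diverge. The lower half-plane follows by reflection.

\subsection{Edge integrals}

Take germs of capacity $\eps$ with $\nu_k$ legs at each $z_k$. Let $\M_j^\eps$ be defined as in \eqref{eq:MK}, with chords forming a network of type $m+\be_j$. One tip $x$ at $z_j$ is left free. Let $f$ be the face that has $x$ on its boundary. The function $H_f(x,\cdot)^h$ extends to a holomorphic differential $\Phi$ of weight $h$ on $f$. Explicitly, $\Phi=(\ud F)^h$, where $F:f\to\HH$ sends $x$ to $\infty$ and is suitably normalized.

Let $\gamma^+$ and $\gamma^-$ be the upper and lower outermost sides of the edges opposite to $z_j$. Set
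\[
E_j^\pm=\M_j^\eps\Big[1\{\gamma^\pm\subset\partial f\}\int_{\gamma^\pm}\Phi\chi_j\Big].
\]
The integral runs from the tip at $z_{j+1}$ to the tip at $z_{j-1}$, along the hyperbolic geodesic of $f$. The branch of $\Phi$ is positive along $\gamma^\pm$ in the reference configuration. In $E_j^\pm$, we give $x$ and the two tips of $\gamma^\pm$ the reference angle $\pm\pi/2$.

In the degenerate case with $j=3$, we use no germ at $z_3$. Then $f$ is the face containing $z_3$, and $\Phi$ is the analytic continuation of $G_1^{\mu_3}(f)$ in its marked point. The path follows two radii and an arc of $\{|\varphi|=1/2\}$.

The following estimates are proved in Appendix~\ref{app:contour}.

\begin{prop}\label{prop:env}
\begin{itemize}
\item[(i)] The $\M_j^\eps$-integral of $\int_{\gamma^\pm}|\Phi\chi_j|$ is bounded.
\item[(ii)] If $z_j$ carries a germ, the part of this integral where an opposite edge meets $\{|\zeta_j|\le R\eps\}$ is $O(\eps^\eta)$.
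\item[(iii)] The corresponding integrals for the arcs of $\partial f$ that lie on the other two germs are $O(\eps^\eta)$.
\item[(iv)] Let $D$ be a simply connected domain bounded by germs and chords. Almost surely, the pullback of each $\chi_k$ from $D$ to the disc is $O((1-|u|)^{\eta-1})$ near the circle.
\end{itemize}
\end{prop}

Part (iv) lets us move contours to the boundary. After conditioning on $D\supset f$, replace the pullback $\chi$ by $\chi(\rho u)$, multiplied by factors $((u-x_k)/(u-x_k/\rho))^2$ at the marked points. These functions are analytic across the circle and vanish at the marked points. As $\rho\uparrow1$, they converge to $\chi$ and obey the same bound.

Suppose that the Poisson kernel $P=\operatorname{Im}F$ satisfies $P\le L(1-|u|)$ on the geodesic. By \eqref{eq:geo}, the absolute integrals are then $O(L^{h-\eta}\sup P^\eta)$. This is $O(r^{\eta-2h})$, where $r$ is the distance from $x$ to the edge, and it is integrable by Lemma~\ref{lem:moments}(b). If $D$ contains a vertex, the dilation preserves monodromies and linear relations. The geodesic then stays away from the center by Beurling's estimate, and its winding is absorbed by \eqref{eq:area}. For the degenerate case with $j=3$, the bound in Appendix~\ref{app:contour} applies instead.

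By dominated convergence, \emph{we may therefore assume in each conditional identity below that $\chi$ is analytic across the boundary and vanishes to second order at the marked points}.

\begin{lem}\label{lem:res}
As $\eps\to0$, the quantity $\omega_j^{-1}E_j^++\omega_jE_j^-$ tends to $2\pi C(m+\be_j;\mu+\ii\be_j)$ for $j=1,3$, and to $0$ for $j=2$.
\end{lem}

\begin{proof}
We drop the index $j$ from $\nu$ and $\mu$, and condition on $D=D_j$. By Proposition~\ref{prop:env}(ii), we may assume that $D$ contains the germ at $z_j$ with room to spare. Let $\theta_k$ be the $\nu-1$ marked points of $D$.

At a boundary point $t$, the value $\Phi(t)$ is the mass of one more chord. By (C) and Lemma~\ref{lem:inward}, its conditional integral is $G^\mu_\nu(D)$, with $t$ as the last marked point. We use the identity
\[
\sn(t-\theta)=\ee^{-\ii(t-\theta-\pi)/2}(1-\ee^{\ii(t-\theta)}),\qquad 0<t-\theta<2\pi.
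\]
For $t\in\gamma^+$, the reference lifts of the $\theta_k$ are $0$ for the $m_{j-1}$ legs towards $z_{j+1}$, and $-\pi$ for the others. The case of $\gamma^-$ is the mirror image. So on $\gamma^\pm$ the conditional integral equals $\exp(\mp\frac{\pi\mu}{2\kappa}\pm\frac{\ii\pi m_{j-1}}\kappa)\,U(t)$, where
\[
U(t)=G^{\mu+\ii}_{\nu-1}(D)\,\varphi'(z_j)^{(\nu-1+\ii\mu)/\kappa}\,\ee^{(\mu-\ii(\nu-1))t/\kappa}\prod_k(1-\ee^{\ii(t-\theta_k)})^{2/\kappa}.
\]
Here we used $\Delta(\nu,\mu)-\Delta(\nu-1,\mu+\ii)=(\nu-1+\ii\mu)/\kappa$.

For $j\ne2$, we have $a_j+1-h=(\nu-1+\ii\mu)/\kappa$. Hence, in the coordinate $t$, the product $U\chi_j$ is $2\pi$-periodic and tends to $\ee^{\ii\pi(1-h)/2}G^{\mu+\ii}_{\nu-1}(D)$ as $t\to\ii\infty$. For $j=2$, it tends to $0$.

Now apply Cauchy's theorem. The arcs on the germs are negligible by Proposition~\ref{prop:env}(iii). On $\gamma^-$ the tangent is reversed, which gives a factor $\ee^{\ii\pi(1-h)}$. Moving the reference angles of the tips of $\gamma^\pm$ to $\pm\pi/2$ gives a factor $\exp(\pm\pi(\mu_{j+1}-\mu_{j-1})/(2\kappa))$. Since $\nu_j+\nu_{j+1}-\nu_{j-1}=2m_{j-1}+1$, the factors combine to $\omega_j^{\mp1}$. We conclude by \eqref{eq:inward} and \eqref{eq:strip}.
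\end{proof}

\subsection{The three-term relation}

Let $T$ be a simply connected domain with three marked points. For a side $\sigma$ of $T$, let $E_\sigma(\chi)$ be the $\Q_T$-integral of $\int_\gamma\Phi\chi$. Here $\gamma$ is a chord joining the ends of $\sigma$, and $\Phi$ is based at the third point and is positive along $\gamma$.

\begin{lem}\label{lem:tripod}
If $\sigma'$ follows $\sigma$ counterclockwise, then $E_{\sigma'}(\chi)=\tau E_\sigma(\chi)$.
\end{lem}

\begin{proof}
Take $T=\HH$ and $x_1<x_2<x_3$. Normalize $\Phi\sim(w-x_k)^{-2h}$ at its base point $x_k$, with the principal branch, and call the resulting functional $E_k$. By Cauchy's theorem, $E_k(\chi)=-\int_\R Z_k\chi$. Here $Z_k$ vanishes on the side opposite to $x_k$. On the other two sides it is, up to the phase of $\Phi$, the pure partition function of two chords in which $w$ is linked to $x_k$.

These partition functions solve one hypergeometric equation in $w$. On each side, the two of them form a basis. Each has exponent $-2h$ at the end to which $w$ is linked, with leading coefficient $H^h$ of the other pair, and exponent $2/\kappa$ at the other end \cite{Dub,PW}.

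Let $Z$ be the continuation of $Z_1$ from $(x_3,\infty)$ to $\HH$. It has pure exponent $2/\kappa$ at $x_3$. Near $x_3$, the functions $Z_1$ and $Z_2$ are the same partition function with $w$ and $x_3$ exchanged. Hence $Z=\ee^{2\pi\ii/\kappa}Z_2$ on $(x_2,x_3)$. On $(-\infty,x_1)$ we have $Z=Z_1$. Comparing the leading coefficients at $x_1$ and $x_2$ gives $Z=Z_1+\ee^{2\pi\ii/\kappa}Z_2$ on $(x_1,x_2)$.

Since $\int_\R Z\chi=0$, we get $E_2=\tau E_1$, and likewise $E_3=\tau E_2$. Finally,
\[
E_{(x_2,x_3)}=E_1,\qquad E_{(x_1,x_2)}=\ee^{2\pi\ii h}E_3=\tau^{-1}E_1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shift} in the generic case]
In $E_j^+$, condition on everything except $\gamma^+$. The result is a network of type $m$ with three free tips on one simply connected face $T$. Its measure does not depend on $j$, and by (C) the chord $\gamma^+$ has measure $\Q_T$. Lemma~\ref{lem:tripod} and \eqref{eq:three} give
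\[
\lambda_1E_1^+/\omega_1=\lambda_2E_2^+/\omega_2+\lambda_3E_3^+/\omega_3.
\]
Add the mirror identity for $E_j^-$ and apply Lemma~\ref{lem:res}. The claim follows, because $r_2+r_3=p_1$ and $r_1+r_2=p_3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shift} in the degenerate case]
We prove the sum of the same two identities, up to an error $O(\eps^\eta)$. Write $\mu=\mu_3$. Condition on the germs at $z_1,z_2$ and on the $N-1$ edges of $m$. Let $T\ni z_3$ be the remaining face, with free tips at $\theta_1<\theta_2<\theta_1+2\pi$. We call $(\theta_1,\theta_2)$ the upper arc and $(\theta_2-2\pi,\theta_1)$ the lower arc.

There are four kinds of configurations. For $j=1,2$, a radial SLE runs from the other free tip to $z_3$. For $j=3$, a chord $\gamma^+$ or $\gamma^-$ cuts off the upper or the lower arc. In each case, the face carries one holomorphic form, a multiple of $\Phi\chi_j$, whose integral along the additional curve is the corresponding summand. For $j=1,2$, the two sides of the curve give the same form, since both correspond to $U\chi_j$ in Lemma~\ref{lem:res}. The germ at $z_3$ contributes $O(\eps^\eta)$.

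Let $\Psi$ be the sum of the conditional integrals of these forms on $\partial T$, with the signs $+,-,-$ for $j=1,2,3$. By Cauchy's theorem in the faces, it suffices to show that $\oint\Psi$ equals the conditional integral of the residue terms of the two forms with $j=3$.

\emph{Step 1: boundary values.} For $\theta<\theta'<\theta''<\theta+2\pi$, consider the mass of a chord from $\theta$ to $\theta'$ together with a radial curve from $\theta''$. We claim that it equals
\begin{multline}\label{eq:vert}
\mathrm{const}\cdot\big(\sn(\theta'-\theta)\sn(\theta''-\theta)\sn(\theta''-\theta')\big)^{2/\kappa}\\
\times\int\big(\sn(u-\theta)\sn(\theta'-u)\sn(\theta''-u)\big)^{-4/\kappa}\ee^{\mu(\theta+\theta'+\theta''-2u)/\kappa}\,\ud u.
\end{multline}
The integral is along a vertical line between $\theta$ and $\theta'$. The constant is chosen so that \eqref{eq:vert} is asymptotic to $(\theta'-\theta)^{-2h}\ee^{\mu\theta''/\kappa}$ as $\theta'\to\theta$.

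The integrand is \eqref{eq:CG} with a charge $-2$ at $u$, and $h(-2)=1$. So \eqref{eq:vert} is a local martingale. Using the midline shows that it is $O((\theta'-\theta)^{-2h}\ee^{\mu\theta''/\kappa})$. Its ratio to $H^h$ is therefore bounded by a multiple of $G_1^\mu$. The function $G_1^\mu$ decreases under growth at any other point $v$: with $X=\cot((\theta''-v)/2)$, its logarithmic derivative is
\[
-\frac{(X-\mu)^2}{2\kappa}-\frac{4-\kappa}{4\kappa}(1+X^2)-\frac{(4-\kappa)^2}{8\kappa}.
\]
So the ratio is a bounded martingale for chordal SLE. Its terminal value is $G_1^\mu$ if $\theta'-\theta\to0$, and zero if $\theta'-\theta\to2\pi$. This proves the claim.

The same proof works without $\theta''$, with $G_0^\mu$ in place of $G_1^\mu$. By analyticity, that version also holds with $\mu+\ii$ in place of $\mu$; the required moment is finite by \cite[Lem.~2.10]{LW}.

\emph{Step 2: $\Psi$ continues analytically.} Let $Z_1,Z_2,Z_3^\pm$ be the functions \eqref{eq:vert} of $t$ for the four kinds. We take the lifts $\theta_2$, $\theta_1$ and $t$, respectively, for the radial curve. The function $Z_3^-$ lives on the upper arc and $Z_3^+$ on the lower arc. Move $t$ over $\theta_1$ from the upper arc to the lower one. The line between $\theta_1$ and $t$ is dragged into three lines, and we find
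\begin{gather*}
Z_1\to\ee^{-2\pi\ii h}Z_1+\ee^{-2\pi\ii/\kappa}\big(Z_3^++\ee^{2\pi\mu/\kappa}Z_2\big),\\
Z_2\to\ee^{2\pi\ii/\kappa}Z_3^+,\qquad Z_3^-\to\ee^{2\pi\ii/\kappa}Z_2.
\end{gather*}
The resulting coefficient of $Z_1$ agrees with that in $\Psi$, because $\Phi\sim(t-\theta_1)^{-2h}$. The coefficient of $Z_3^+$ agrees exactly when \eqref{eq:three} holds in the upper half-plane. For the reverse continuation, the coefficient of $Z_3^-$ agrees by the relation in the lower half-plane. These three linear conditions say that $\Psi$ continues across $\theta_1$. The same holds at $\theta_2$. Thus $\Psi$ is holomorphic and periodic in $\{\operatorname{Im}t>0\}$.

\emph{Step 3: the residue.} By \eqref{eq:three}, $\Psi$ is the sum of the continuations of its two terms with $j=3$, plus a multiple of $\chi_1\,(Z_1-\ee^{-4\pi\ii/\kappa}Z_2)$. The last bracket is the integral over a loop around $t$ based at $\ii\infty$. It is $O(\ee^{-2\operatorname{Im}t/\kappa})$, while $\chi_1$ is bounded in the coordinate $t$.

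In the other two terms, we let $t\to\ii\infty$ under the integral sign. The factors involving $t$ become $\ee^{\mu t/\kappa}\ee^{\ii(\theta+\theta'-2u)/\kappa}$. This gives the version of \eqref{eq:vert} without $\theta''$, with parameter $\mu+\ii$. By Step~1, these limits are the required residue terms.
\end{proof}

\section{Solution of the shift equation}\label{sec:solve}

Let $\mathcal C(m;\mu)=\mathcal S(p^+)\mathcal S(p^-)$, and set $\phi_m=C(m;\cdot)/\mathcal C(m;\cdot)$. The function $\mathcal C$ has no zeros or poles on the strips \eqref{eq:strip}.

For the network $m+\be_j$ at $\mu+\ii\be_j$, we have $p^+=p-b\be_j$ with $p$ as in Section~\ref{sec:shift}, while $p^-$ does not depend on $j$. By \eqref{eq:shiftGamma}, $\mathcal S(p-b\be_j)$ equals $\Gamma(p_j)\Gamma(\frac{1+p_{j+1}+p_{j-1}-p_j}2)$ times a symmetric function of $p$. Hence Proposition~\ref{prop:shift} and its complex conjugate read
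\begin{equation}\label{eq:phishift}
\phi_{m+\be_1}(\mu\pm\ii\be_1)=\phi_{m+\be_3}(\mu\pm\ii\be_3),\qquad\mu\in\R^3.
\end{equation}
The relations obtained by permuting the vertices hold as well.

\subsection{A sharp moment bound}

\begin{lem}\label{lem:koebe}
Let $m=(0,0,N)$ with $N\ge2$, and let $\CR$ be the conformal radius of the face at $z_3$. As $\lambda\to\infty$,
\[
\M[\CR^\lambda]\le4^\lambda\exp\Big(-\pi\Big(N-1+\frac\kappa4-o(1)\Big)\sqrt{2\lambda/\kappa}\Big).
\]
\end{lem}

\begin{proof}
Grow the germ at $z_1$. Let $r=1/|g(1)|$ and $\vartheta_k=\xi_k-\arg g(1)$. The network contains the point $1$, so Koebe's theorem gives $\CR\le4r(1+r)^{-2}/\capa K$ at every time. By the Loewner equation, this bound equals $4\exp(-\int\sum_kD(r,\vartheta_k)\ud t)$, where
\[
D(r,\vartheta)=\frac{4r\sin^2(\vartheta/2)}{|1-r\ee^{\ii\vartheta}|^2},\qquad \frac{\dot r}r=\sum_k\frac{1-r^2}{|1-r\ee^{\ii\vartheta_k}|^2}.
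\]
Stop when $r=1-\eta$. By Lemma~\ref{lem:moments}(a), $\M$ has a bounded density with respect to $\mathsf P$ up to this time.

For $r\in[\eta,1-\eta]$, choose a smooth function $0\le W(r,\vartheta)\le\eta$, periodic in $\vartheta$, such that
\[
\frac\kappa2W_\vartheta^2\le(1-\eta)D,\qquad W=(1-\eta)\frac{\sqrt{2r/\kappa}}{1-r}\,\frac{\vartheta^2}2\quad\text{near }\vartheta=0.
\]
Let $A'(r)=(1-2\eta)\sqrt{2/\kappa}\,(\frac\kappa2+2N-2)/(\sqrt r(1+r))$. We claim that, for large $\lambda$,
\[
\exp\Big(-\lambda\int\sum_kD\,\ud t-\sqrt\lambda\sum_kW(r,\vartheta_k)+\sqrt\lambda A(r)\Big)
\]
is a supermartingale. By \eqref{eq:Dyson}, its relative drift is at most $-\eta\lambda\sum_kD+\sqrt\lambda\,J$, where $J$ is a continuous function of $r$ and the $\vartheta_k$. When all the $\vartheta_k$ vanish,
\[
J=A'(r)\,Nr\,\frac{1+r}{1-r}-N\Big(\frac\kappa2+2N-2\Big)W_{\vartheta\vartheta}(r,0)<0.
\]
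Away from that point, the first term of the drift dominates. This proves the claim. Since $\int_0^1\ud r/(\sqrt r(1+r))=\pi/2$, the lemma follows on letting $\eta\to0$.
\end{proof}

\subsection{Networks with a fixed number of edges}

\begin{prop}\label{prop:const}
For $N\ge2$, the function $\phi_m$ is a constant $c_N$ that depends only on $N$.
\end{prop}

\begin{proof}
Fix a real $\mu_2$. Let $\phi=\phi_{(0,0,N)}$ and $\phi'=\phi_{(1,0,N-1)}$, viewed as functions of $(\mu_1,\mu_3)$. By \eqref{eq:phishift},
\[
\phi(\mu_1,\mu_3+\ii)=\phi'(\mu_1+\ii,\mu_3).
\]
The left side extends in $\mu_3$, and the right side extends in $\mu_1$. By the cross theorem, $\phi$ extends to a convex tube. Its base contains the segments $\{0\}\times[-1,1]$ and $[-2,0]\times\{1\}$.

On this tube, the conjugate relation gives
\[
\phi(\mu_1-2\ii,\mu_3+\ii)=\phi'(\mu_1-\ii,\mu_3)=\phi(\mu_1,\mu_3-\ii).
\]
So $\phi$ has the period $(-2\ii,2\ii)$. It is also even in $\mu_3$, since $G_0^\mu$ is even in $\mu$. We apply Bochner's theorem to the union of the tube and its reflection, and then to the translates by each period in turn. It follows that $\phi$ is entire, with periods $(2\ii,\pm2\ii)$. In particular, it is $4\ii$-periodic in $\mu_3$.

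Let $\mu_1$ be real, and let $\operatorname{Re}\mu_3\to\infty$ with $|\operatorname{Im}\mu_3|\le2$. Then $C=\M[\CR^\lambda]$, with $\lambda=-\Delta(0,\mu_3)$. The expansion
\[
\log\Gamma_\beta\Big(\frac{\beta+\beta^{-1}}2+z\Big)=-\frac{z^2}2\log z+\frac34z^2+O(\log|z|)
\]
gives
\[
\log|\mathcal C|=\operatorname{Re}\lambda\,\log4-\pi\Big(N-1+\frac\kappa4\Big)\frac{\operatorname{Re}\mu_3}\kappa+O(\log|\mu_3|).
\]
By Lemma~\ref{lem:koebe}, applied to $\operatorname{Re}\lambda$, we get $|\phi|\le\ee^{o(|\mu_3|)}$. An even periodic entire function with this growth is constant. So $\phi$ does not depend on $\mu_3$.

By \eqref{eq:phishift} and induction, $\phi_{(k,0,N-k)}(\mu_1,\mu_3)=\phi(\mu_1-\ii k,\mu_3+\ii k)$. For $k=N$, the left side does not depend on $\mu_1$, by symmetry. So $\phi$ does not depend on $\mu_1$, and by symmetry it does not depend on $\mu_2$. Finally, \eqref{eq:phishift} and \eqref{eq:strip} carry this constant to every network with $N$ edges.
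\end{proof}

\subsection{Changing the number of edges}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to compute $c_{N+1}/c_N$. Take $m=(0,0,N)$ and $\mu_1=\mu_2=0$. Let $X(a)=\M[\CR^{-a}]$ and $a_0=\Delta(2,0)=1-\kappa/8$. By Proposition~\ref{prop:const}, $X$ extends analytically to $a<a_0$. It is a Laplace transform of a positive measure, so by Landau's theorem it is finite there. We compute its residue at $a_0$ in two ways.

Put $\mu_3=\ii y$ and let $y\uparrow2$. Then $p_3^-\to b$, and $p_3^++b\sim a_0-a$. By \eqref{eq:shiftGamma},
\begin{equation}\label{eq:res1}
(a_0-a)X(a)\to c_N\,\frac{\beta^{1-b}\Gamma(b)}\pi\,\mathcal C((1,1,N-1);0).
\end{equation}

For a chord $e$, let $\varpi_e$ be its harmonic measure from $z_3$ in the face. Choose a Lipschitz function $0\le\psi\le1$ that vanishes on $[0,1/4]$ and satisfies $\psi(x)+\psi(1-x)=1$. By Beurling's estimate, the germs have harmonic measure $O(\CR^{1/2})$. Hence $\sum_e\psi(\varpi_e)=1+O(\CR^{1/2})$, and the error contributes a bounded amount to $X(a)$.

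Given the other curves, $e$ is a chordal SLE in a domain $D_e$. If $z_3\in D_e$, let $\theta$ be the angle between the endpoints of $e$, seen from $z_3$. By \cite[Lem.~2.10]{LW} and the boundary estimate of \cite{AK}, the conditional expectation of $(a_0-a)\CR^{-a}\psi(\varpi_e)$ is bounded by a multiple of $\CR(D_e)^{-a}\sn(\theta)^{2b-1}$. It converges to
\[
c_*\,\CR(D_e)^{-a_0}\sn(\theta)^{2b-1}=c_*\frac{G_2^0(D_e)}{H_{D_e}^h},\qquad
c_*=\frac{2^{2-2b}a_0}{\int_0^\pi\sin^{2b}}=\frac{\Gamma(b)^2}{\pi\,\Gamma(2b-1)}.
\]
By (C), \eqref{eq:inward} and dominated convergence, $(a_0-a)X(a)\to c_*\,C((1,1,N-1);0)$. Comparing with \eqref{eq:res1} gives $c_{N+1}/c_N=\beta^{1-b}\Gamma(2b-1)/\Gamma(b)$.
\end{proof}

\begin{proof}[Proofs of Corollaries~\ref{cor:JNRR} and~\ref{cor:cap}]
We have $p_j^\pm=br_j\mp s_j$, with $(r_j,s_j)$ as in \eqref{eq:JNRR}. Hence $\mathcal C=\mathsf C_{123}\prod_{j,\pm}\Gamma_*(p_j^\pm+b)$. In the normalized ratio, these last factors cancel up to a constant. The powers of $N$ cancel too, because $\sum n_j=2N$.

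Now let $m=(0,0,N)$ and $\mu_1=\mu_2=\mu$. The total twist $\Theta_1+\Theta_2$ does not depend on $z_3$. By Lemma~\ref{lem:inward}, $\M$ is then a multiple of the law of whole-plane $N$-radial SLE from $0$ to $1$. Since $\CR=1/\capa(\gamma)$, Theorem~\ref{thm:main} and Landau's theorem give the moments.
\end{proof}

\appendix
\section{Estimates for SLE measures}\label{app:measure}

In the appendices, implied constants depend only on $\kappa$, $m$, $\mu$ and the exponents. We use Koebe's and Beurling's estimates and extremal length as in \cite{GM}. Let $g_j$ be the exterior map of $K_j$, and let $\|\Theta\|=\sum|\Theta_j|$.

We call hulls \emph{macroscopic} if their capacities are comparable to a fixed small $r_0$. We also allow further growth, as long as each $g_j$ keeps the other hulls and vertices at a definite distance from the unit circle. The conformal type of $\Omega$ then stays in a compact set, and $\Lambda(K)$ is bounded. The \emph{model metric} on $\Omega$ is $|\ud g_j|$ near $K_j$ and spherical elsewhere. It has bounded area.

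We first compare a chord with its lift $\tilde\gamma$ to the universal cover $\tilde\Omega$, an idea used for the annulus in \cite{Law}. Fix a homotopy class. Let $D_t$ be the complement in $\tilde\Omega$ of all the lifts of $\gamma[0,t]$.

\begin{lem}\label{lem:cover}
The class has $\Q_\Omega$-mass $\lesssim H_{\tilde\Omega}^h$. More generally, let $F\ge0$ be a function of a marked simply connected domain that decreases with the domain. Suppose that $F/H^h$ has drift at most $-J\le0$ along chordal SLE. Then
\[
\Q_\Omega\Big[\int J(D_t)\,\ud t\Big]\lesssim F(\tilde\Omega).
\]
\end{lem}

\begin{proof}
For a contractible Brownian loop in $\Omega$, let $k$ be the number of lifts of $\gamma[0,t]$ met by a fixed lift of the loop. Let $\B_t^*$ be the integral of $(k-1)_+$. Compare both measures with $\Q_U$, for a thin neighborhood $U$ of $\gamma$. This shows that, on simple curves, $\Q_\Omega$ has density $\exp(\frac c2(\B^*_\infty-\B^{\rm nc}))$ with respect to $\Q_{\tilde\Omega}$. Here $\B^{\rm nc}$ is the mass of the non-contractible loops that meet $\gamma$, and it is bounded.

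The process $\B_t^*$ grows by the loops that first meet $\tilde\gamma$ at time $t$ and have already met another lift. It is therefore the compensator in the restriction martingale of \cite{LSW} for the subdomain $D_t$. Consider
\[
S_t=\ee^{c\B_t^*/2}\big(H_{D_t}/H_{\tilde\Omega\setminus\tilde\gamma[0,t]}\big)^h.
\]
Under SLE in $\tilde\Omega$, its only drift comes from the growth of the other lifts, and that drift is negative. For the same reason, $S_t(F/H^h)(D_t)+\int_0^tSJ$ is a supermartingale. On simple curves, $S_t\to\ee^{c\B_\infty^*/2}$. Both claims follow from Fatou's lemma.
\end{proof}

\begin{lem}\label{lem:moments}
For macroscopic hulls and every $\lambda>0$, the following hold.
\begin{itemize}
\item[(a)] $\M_K[\ee^{\lambda\|\Theta\|}]\lesssim1$. The analogous bound holds for chords across an annulus.
\item[(b)] Let $a<\min(2b-1,2)$. Let $A$ be a union of continua meeting $K_j$, at extremal distance $L$ from $\{|g_j|=2\}$. Restricted to the event that an edge opposite to $z_j$ meets $A$, the integral in (a) is $\lesssim\ee^{-\pi aL}$. For $A=\{|\zeta_j|\le\delta\}$, this is $\lesssim\delta^{a/2}$.
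\item[(c)] If $n_3=0$ and $a<1/2$, then $\M_K[\ee^{\lambda\|\Theta\|}\CR^{-a}]\lesssim1$.
\end{itemize}
\end{lem}

\begin{proof}
Growing the germs slightly and using the mixing bound removes the factors $|\sn(\xi_k-\xi_l)|^{-2/\kappa}$ in \eqref{eq:MK}. So it suffices to bound $\Q_\Omega$. Sample the edges one at a time. By (C), Lemma~\ref{lem:cover} and the monotonicity of $H$, an edge that makes $k$ and $l$ turns at its two ends has mass $\lesssim\ee^{-\eta(|k|+|l|)}$.

(a) By H\"older's inequality, it suffices to treat the number of turns $k$ of the first edge around $K_j$. Grow this edge from $K_j$ until $g_j$ brings another hull within distance $\ee^{-R}$ of the circle. Up to that time, the capacity is bounded, and $\W_\Omega$ has a bounded density with respect to radial SLE. So the number of turns made has Gaussian tails. Afterwards, each turn has hyperbolic length at least $R$. By Lemma~\ref{lem:cover}, $k'$ further turns cost $O_R(\ee^{-\eta R|k'|})$. Now take $R$ large.

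If $n_3=0$, the twists are measured relative to the point $z_3$. In this case, the second edge must follow the first, along a path of model length $\gtrsim\|\Theta\|$. By \eqref{eq:area}, its mass is $\lesssim\ee^{-\eta\|\Theta\|^2}$.

(b) and (c). By (a) and H\"older's inequality, we may drop the weight, treat only the first edge, and take the exponents close to their upper bounds. Fix $a$ slightly below $\min(2b-1,2)$.

Map the domain to $\HH$, with the tip at $0$ and the target at $\infty$. Let $V_1,V_2$ be two real points of the same sign, or two conjugate points. Put $q_k=1/V_k$ and $u^2=|V_1-V_2|^2/|V_1V_2|$. Let
\[
F=H^h\,H(V_1,V_2)^\sigma\,u^a.
\]
In the real case we take $\sigma=1$. In the conjugate case we take $H(V_1,V_2)=\CR(V_1)^{-2}$ and $\sigma<\kappa a/16$, which can be arbitrarily close to $1/4$ or larger.

By It\^o's formula, the relative drift of $F/H^h$ is
\[
(q_1-q_2)^2\Big(\frac a2\Big(\frac{\kappa(a+2)}4-2\Big)-2\sigma\Big)+\frac a2(\kappa a+\kappa-8)\,q_1q_2\le-\eta\,(|q_1|^2+|q_2|^2).
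\]
Under growth at another point $v$, put $q_0=-1/v$ and $q_k=1/(V_k-v)$. The logarithmic derivative of $F$ is then
\[
-2hq_0^2-2\sigma(q_1-q_2)^2+a\big(q_0(q_1+q_2)-2q_1q_2\big).
\]
It is nonpositive, because $a\le4h$, and because $a\le4\sigma$ in the real case and $a\ge4\sigma$ in the conjugate case. Since $a\le2$, the drift dominates the rate $|q_1-q_2|^2H(V_1,V_2)^\sigma$ at which $\tilde\gamma$ changes $H(V_1,V_2)^\sigma$.

The change caused by another lift of $\gamma$ equals the change that $\tilde\gamma$ causes at another lift of $(V_1,V_2)$. By Lemma~\ref{lem:cover}, the integral of the total change is $\lesssim\sum F(\tilde\Omega)$, where the sum is over all lifts of the pair. The critical exponent of the covering group is less than one, uniformly, so it is less than $a$. Thus the sum converges, up to a factor $1+|k|+|l|$. The conjugate case at $z_3$ gives (c).

In the real case, take $V_1,V_2$ at distance $2\delta$ on either side of a boundary point. If the edge enters the half-disc of radius $\delta$ around that point, then $H(V_1,V_2)$ drops by a definite factor. So this event has mass $\lesssim\delta^a$. Finally, the union of $g_j(A)$ and its reflection has logarithmic capacity $\lesssim\ee^{-\pi L}$. By Cartan's lemma, $g_j(A)$ is covered by half-discs whose radii satisfy $\sum\delta_k^a\lesssim\ee^{-\pi aL}$.
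\end{proof}

\section{Proof of Proposition~\ref{prop:env}}\label{app:contour}

Let $P=\operatorname{Im}F$ be the Poisson kernel of $f$ at $x$. Let $\|\chi\|=|\chi|\,|\zeta_k|^{1-h}$, in the coordinate of the nearest vertex. Along a geodesic $\ell$ with hyperbolic arc length $\ud s$, we have $|\Phi\chi|\asymp P^h\CR_f^{1-h}|\chi|\,\ud s$. Here $h\le1$, $\CR_f\lesssim|\zeta_k|$, and $P$ decays exponentially along $\ell$. Hence, for any $S\subset\ell$,
\begin{equation}\label{eq:geo}
\int_S|\Phi\chi|\lesssim\sup_SP^\eta\cdot\sup_SP^{h-\eta}\|\chi\|.
\end{equation}
Suppose that the distance from $x$ to $w$ within $f$ is $L\ge1$, for a conformal metric of bounded area that is normalized at $x$. Then the length--area inequality gives
\begin{equation}\label{eq:area}
P(w)\lesssim\ee^{-\eta L^2}.
\end{equation}

\subsection{An estimate for germs}

Consider the germ at one vertex, with $\nu$ legs and spiraling rate $\mu$. For $w$ outside the germ, set
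\[
d_t=\log|g_t(w)|,\qquad V_t=\arg w-\arg g_t(w).
\]
At the vertex $z_j$, the leg with tip $x$ is frozen at capacity $\eps$, and the others continue as a $(\nu-1)$-radial SLE. Let $Y_t$ be the martingale $G_\nu/G_{\nu-1}$, normalized to be $1$ at capacity $\eps$, and then divided by the factors $|g_t(x)-\ee^{\ii\xi_k}|^{2/\kappa}$. Let $\rho_t=|g_t(w)-g_t(x)|$. If no leg is frozen, put $Y=\rho=1$ and ignore $x$.

For a time $t$, define
\[
I_s=\int_s^t\sum_k\big(|g_v(x)-\ee^{\ii\xi_k}|^{-2}+|g_v(w)-\ee^{\ii\xi_k}|^{-2}\big)\ud v,
\]
where the sum is over the growing tips. Between the times $s\in[t-1,t]$ and $t$, the product $|g'(x)|\,d$ decreases by a factor $\ee^{-\eta I_s}$. The arguments of $g(x)$ and $g(w)$ move by $O(I_s^{1/2})$.

\begin{lem}\label{lem:germ}
Let $q\in(0,1]$, $h'>h(q)$ and $\lambda\in\R$, and put $\mu'=(\nu\mu+\kappa\lambda)/(\nu+q)$. Then $\mathbb E[Y_t]\lesssim1$, and for $\delta\lesssim\capa K_t$,
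\[
\mathbb E\Big[\sup_{|w|\asymp\delta}\ \inf_{s\in[t-1,t]}Y_s\,\rho_s^{2q/\kappa}d_s^{h'}\ee^{\lambda V_s-\eta I_s}\Big]\lesssim\Big(\frac\delta{\capa K_t}\Big)^{\Delta(\nu+q,\mu')-\Delta(\nu,\mu)}.
\]
\end{lem}

\begin{proof}
Let $\Pi_s=\prod_k|g_s(x)-\ee^{\ii\xi_k}|^{2/\kappa}|g_s(w)-\ee^{\ii\xi_k}|^{2q/\kappa}$. It is bounded below by a negative power of $|\dot I_s|$. By H\"older's inequality, $\int_{t-1}^t\Pi_s\ee^{\eta I_s}\ud s\gtrsim1$. So it suffices to bound $\mathbb E\sup_wX_s(w)$ for fixed $s$, where
\[
X_s=Y_s\Pi_s\,\rho_s^{2q/\kappa}d_s^{h'}\ee^{\lambda V_s}.
\]
The same argument without $w$ gives $\mathbb E[Y_t]\lesssim1$.

Fix $w$, and start at capacity $\delta/R$. Use \eqref{eq:CG} with spiraling rate $\mu'$, and with charges $\frac q2\pm\frac\ii2(\mu'-\mu)$ at $t(w)$ and its conjugate. We have $\arg\sn(t-\theta)=-(\operatorname{Re}t-\theta)/2+O(1)$. So the lifted angles of the tips cancel against those in $G^\mu_\nu$. The ratio of the two martingales is comparable to
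\[
(\capa K_s)^{\Delta(\nu+q,\mu')-\Delta(\nu,\mu)}\,X_s\,d_s^{h(q)-h'}\,\Upsilon_s^{O(1)}\,\ee^{O(\arg t_s'(w))},
\]
where $\Upsilon_s$ is the conformal radius at $w$ divided by $\delta$. The Loewner equation and the Cauchy--Schwarz inequality give
\[
|\arg t_s'(w)|^2\lesssim(1+|\log d_s|)(1+|\log\Upsilon_s|).
\]
Hence $\mathbb E[X_s\Upsilon_s^R]$ satisfies the required bound for large $R$.

To take the supremum, follow the geodesic from $w$ to $\infty$. Within Euclidean distance $|w|/4$, it contains a point $w'$, at some hyperbolic distance $l$ from $w$, with $\Upsilon(w')\gtrsim(1+l)^{-2}$. From $w$ to $w'$, the quantity $d$ grows like $\ee^l$, while $\rho$ and $\Pi$ increase and $V$ changes by $O(1)$. So $X_s(w)\lesssim X_s(w')\Upsilon(w')^{R+2}$. This is $\lesssim\delta^{-2}$ times the area integral of $X_s\Upsilon_s^R$ over an annulus of scale $\delta$.
\end{proof}

\subsection{The edge integrals}

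Grow the germs, with $x$ frozen, up to a time $t$ for the germ at $z_j$. Let $\xi_x$ be the lifted argument of $g_t(x)$, and let $P_t$ be $P$ in the coordinate $g_t$ at $x$. By \eqref{eq:MK}, the measure $P^h\,\M_j^\eps$ is a constant times the germ average of
\begin{equation}\label{eq:star}
Y_t\,(\capa K_t)^{-(2\nu_j-1)/(2\kappa)}\,\ee^{\mu_j\xi_x/\kappa}\,P_t^h\,\M_K.
\end{equation}
We split the geodesic according to the nearest vertex $z_k$ and the dyadic scale $\delta$ of $|\zeta_k|$, and we use \eqref{eq:geo}. Write $\nu$ and $\mu$ for $\nu_k$ and $\mu_k$.

\emph{Case 1: $w$ cannot be joined to $x$ in $f\cap\{|\zeta_j|\le Rr_0\}$.} Take macroscopic germs, and let $L$ be the model distance from $x$ to $w$ in $f$. The monodromy of $\chi_j$ grows at most exponentially in $L+\|\Theta\|$. So the local exponents give
\begin{equation}\label{eq:chi}
\|\chi_j\|\lesssim\ee^{O(L+\|\Theta\|)}\big(\delta^{1-(\nu+1)/\kappa}\ee^{\mu V/\kappa}+\delta^{(\nu-1)/\kappa}\ee^{-\mu V/\kappa}\big).
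\end{equation}
Possible logarithms, for $\mu=0$, cost a factor $\delta^{-\eta}\ee^{\eta|V|}$. A small power of \eqref{eq:area} absorbs $\ee^{O(L)}$, and Lemma~\ref{lem:moments}(a) absorbs the twists.

If $k\ne j$, we have $P_t\lesssim d_t$. If $k=j$, then $f$ crosses twice the half-annulus around $g_s(x)$ with radii $\rho_s$ and $1$. Hence $P_s\lesssim d_s\rho_s^2$ for each $s\in[t-1,t]$. We interpolate this with the same bound at time $t$, and recall that $2h\ge2/\kappa$.

In both situations, Lemma~\ref{lem:germ} applies with $q$ close to $1$ and $\lambda=\pm\mu/\kappa$. Its exponent is then at least $(2\nu+1)/(2\kappa)-\eta$. Together with \eqref{eq:chi}, the scale $\delta$ contributes
\[
\lesssim\delta^{-\eta}\big(\delta^{1-1/(2\kappa)}+\delta^{(4\nu-1)/(2\kappa)}\big)\lesssim\delta^{\eta}.
\]

\emph{Case 2: $w$ can be so joined.} Then $k=j$ and $\|\chi_j\|\lesssim\delta^{(\nu-1)/\kappa}\ee^{-\mu\arg w/\kappa}$. The edge $\gamma^\pm$ has harmonic measure $1/2$ from each point of its geodesic. So it meets $\{|\zeta_j|\le R\delta\}$.

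Suppose first that $\delta\ge R^2\eps$, and choose $t$ with $\capa K_t=\delta/R$. Let $L$ be the distance from $x$ to $w$ in $f$ for the metric $|\ud g_t|$ restricted to $\{|g_t|\le3R\}$. An excursion of a simple path outside a circle turns by less than $2\pi$. Hence $\arg w=\xi_x+O(1+L)$. By \eqref{eq:area}, \eqref{eq:star} and Lemma~\ref{lem:moments}(b), this scale contributes
\[
\lesssim\mathbb E[Y_t]\,\delta^{-1/(2\kappa)}\delta^{a/2}.
\]
We may take $a$ close to $1$ or larger, so the exponent is positive.

Suppose next that $\delta\le R^2\eps$, and use the germ of capacity $\eps$. Split further according to the dyadic size of $\rho=|g(w)-g(x)|$. We have $P^h\lesssim d^{h'}\rho^{-h-h'}$ for small $h'>0$. The edge enters a half-disc of radius $R\rho$ around $g(x)$, which by Lemma~\ref{lem:moments}(b) costs $(\rho\,\eps^{1/2})^a$. We may take $a>h+h'$. The variable $Y$ is square integrable at capacity $\eps$. Lemma~\ref{lem:germ}, with no frozen leg, small $q$ and $\lambda=-2\mu/\kappa$, bounds the second moment of $\sup d^{h'}\ee^{-\mu V/\kappa}$, since $|\mu'|\le|\mu|$. So this scale contributes
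\[
\lesssim\eps^{a/2-1/(2\kappa)}(\delta/\eps)^{(\nu-1)/\kappa}.
\]

Summing over the scales proves (i). On the event in (ii), Lemma~\ref{lem:moments}(b) gives a factor $\eps^{a/2}$ in Case~1. In Case~2, it replaces $\delta^{a/2}$ by $\eps^{a/2}$. This proves (ii). The geodesics in (iii) have diameter $O(\eps)$, by the Gehring--Hayman theorem, so only the scales $\delta\lesssim\eps$ of Case~1 occur.

For (iv), the bounds $P\lesssim d$ and \eqref{eq:area} also hold for the Green's function of $D$, with a random constant. By \eqref{eq:chi} and Lemma~\ref{lem:germ}, the function $(1-|u|)^{h-\eta}\|\chi_k\|$ is almost surely bounded near the circle. This is the claim.

It remains to treat the degenerate case with $j=3$. Let $P$ be the Green's function of $f$ with pole at $z_3$. On the path of integration, $\Phi$ is as above, with the extra factor $\CR^{-\Delta(1,\mu_3)}\ee^{\mu_3t/\kappa}$. By the rotation theorem, the winding around $z_3$ is $O(1+|\log P|)$. For small $\mu_3\ne0$, it therefore costs only a factor $P^{-\eta}$. Apart from this winding and the monodromy, $\|\chi_3\|$ is bounded near $z_3$, because $\nu_3=1$ and $\kappa\ge2$. Near $z_1$ and $z_2$, Case~1 applies. Since $\Delta(1,\mu_3)\le1/4$, Lemma~\ref{lem:moments}(c) absorbs the conformal radius. \qed

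\end{document}
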